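\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Proba}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\TV}{d_{\mathrm{TV}}}
\DeclareMathOperator{\haf}{haf}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\geo}{geo}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
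\newtheorem{remark}[theorem]{Remark}
\makeatletter
\renewcommand{\section}{\@startsection{section}{1}{0mm}{-2\baselineskip}{\baselineskip}{\normalfont\large\scshape\centering}}
\renewcommand{\subsection}{\@startsection{subsection}{2}{0mm}{-\baselineskip}{-0.5em}{\normalfont\bfseries\itshape}}
\makeatother

\title{Classical simulation of Gaussian boson sampling\\ after the loss of a single photon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that Gaussian boson sampling, with equally squeezed inputs and a Haar-random interferometer, can be simulated classically with vanishing error as soon as one photon is lost. If a fixed number $k\geq1$ of the $n$ photons are lost, a polynomial-time algorithm samples from a law $q$ whose distance to the true law $p^{(k)}$ satisfies
\[
\E\,\TV\big(q,p^{(k)}\big)\leq n^{\frac14-\frac k3+o(1)}.
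\]
This holds whenever the number of photons per mode is bounded. The best previous result required the loss of a constant fraction of the photons.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Loss in Gaussian boson sampling.}
In Gaussian boson sampling \cite{HKS}, each of $m$ optical modes is prepared in a squeezed vacuum of parameter $r$, the modes are mixed by a unitary matrix $U$, and the photons in each mode are counted. The total number $n$ of photons is even, with mean $\bar n=m\sinh^2r$. Given $n$, the pattern $x=(x_1,\dots,x_m)$ has probability
\begin{equation}\label{model}
p(x)=\frac{|\haf B_x|^2}{\nu_n\,x_1!\cdots x_m!},\qquad B=UU^{\mathsf T},\qquad \nu_n=\binom{m/2+n/2-1}{n/2},
\end{equation}
where $B_x$ contains the $i$-th row and column of $B$ repeated $x_i$ times. Like the single-photon model of Aaronson and Arkhipov \cite{AA}, this law is conjectured to be hard to sample classically when $U$ is Haar distributed. Variants of it underlie the photonic claims of quantum advantage \cite{Zhong,Madsen}.

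Experiments lose photons, and it is a basic problem to decide how many may be lost before the sampling becomes easy. Aaronson and Brod \cite{AB} raised this problem for single-photon inputs. For squeezed inputs, Go, Oh and Jeong \cite{GOJ} showed that the conjectural hardness persists when $O(\log\bar n)$ photons are lost. In the other direction, Qi, Brod, Quesada and Garc\'ia-Patr\'on \cite{Qi} gave a classical simulation when only about $\sqrt{\bar n}$ photons survive.

The gap has recently narrowed. Lim \cite{Lim} gave a polynomial-time sampler for the model above, with Haar-random $U$ and bounded $r$, when each photon survives with a fixed probability $\eta<1$. Go and Jeong \cite{GJ} treat single-photon inputs, and Angrisani and Mhiri \cite{AM} treat thermal loss, again at a fixed rate. These theorems leave open the range between a logarithmic number and a constant fraction of lost photons.

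We show that the whole of this range is classically easy, to any inverse polynomial accuracy. If one only asks for an error tending to zero, a single lost photon is enough.

\subsection{Main result.}
Let $p^{(k)}$ be the law obtained by drawing a pattern from (\ref{model}) and deleting $k$ of its $n$ photons, chosen uniformly at random.

\begin{theorem}\label{main}
Fix $\mu_0>0$ and an integer $k\geq1$. There is a randomised classical algorithm which, given an $m\times m$ unitary matrix $U$ and an even $n$ with $k<n\leq\mu_0m$, runs in time $m^{O(1)}n^{O(k)}$ and outputs a pattern whose law $q$ has the following property. If $U$ is Haar distributed, then for every $\eps>0$
\begin{equation}\label{mainbound}
\E\,\TV\big(q,p^{(k)}\big)\ll_{\mu_0,k,\eps}n^{\frac14-\frac k3+\eps}.
\end{equation}
\end{theorem}

\noindent Time is counted in exact arithmetic operations, and the constants in the exponents of the running time are absolute. The bound is uniform in $m$. It therefore covers the collision-free regime, the saturated regime $m\asymp n$, and everything in between.

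\begin{remark}
We need all the inputs to be equally squeezed, the loss to be uniform and $U$ to be Haar distributed, as in \cite{Lim}. The exponent of the running time is large, and we make no claim about experiments of the present size.
\end{remark}

The usual approach to such results, going back to Kalai and Kindler \cite{KK} (see also \cite{AGLLV,OJF}), is to expand the output law in orthogonal polynomials and to show that noise makes the high degrees small in $L^2$. For bounded $k$ they are not small in $L^2$. Our main step is to prove that a smoothly truncated high-degree part is nevertheless small in $L^1$.

\subsection{Consequences.}
We begin with the physical model, in which $n$ is random and each photon survives independently with probability $\eta$. Write $\Lambda=(1-\eta)\bar n$ for the mean number of lost photons.

\begin{corollary}[Vanishing loss rates]\label{uniform}
Suppose that $r$ is bounded and $U$ is Haar distributed.
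\begin{enumerate}
\item If $\Lambda\to\infty$, however slowly, the output can be sampled in polynomial time with expected total variation error $o(1)$.
\item For each fixed $A\geq1$, if $\Lambda\geq4A\log\bar n$, it can be sampled in time $m^{O(1)}\bar n^{O(A)}$ with expected error $O(\bar n^{-A})$.
\end{enumerate}
The same holds with threshold detectors.
\end{corollary}

\begin{proof}
Draw $n/2$ from its negative binomial law. Except with probability $O(e^{-c\bar n})$ we have $\bar n/2\leq n\leq2\bar n$. Next draw the binomial number $k'$ of lost photons. Then $\Proba(k'<k)\leq2^k\,\E\,2^{-k'}\leq2^ke^{-\Lambda/4}$. If $k'\geq k$, run the algorithm of Theorem \ref{main} and delete $k'-k$ further photons at random. Take $k=1$ for the first claim and $k=\lceil3A\rceil+1$ for the second. The output of threshold detectors is a function of the pattern.
\end{proof}

Thus every inverse polynomial accuracy is reached in polynomial time once $\Lambda/\log\bar n\to\infty$. This complements the range $\Lambda=O(\log\bar n)$ of \cite{GOJ}. The theorem also says something about the experiment without any loss.

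\begin{corollary}[All photons but one]
In polynomial time one can generate a pattern $x'$ which can be coupled with a sample $x$ of (\ref{model}) so that, with probability $1-O(n^{-1/13})$, it equals $x$ with one photon removed.
\end{corollary}

\begin{proof}
Take $k=1$, and couple $q$ and $p^{(1)}$ optimally for each $U$.
\end{proof}

\subsection{Notations.}
The relations $f\ll g$ and $f=O(g)$ have the same meaning. Implied constants may depend on $\mu_0$, $k$, $\eps$ and other fixed parameters, but never on $m$, and $n$ is assumed large. We write $O^*(g)$ for $O(g\,(\log n)^{O(1)})$. A quantity is \emph{negligible} if it is $O_A(n^{-A})$ for every $A$.

Rising and falling factorials are $(a)_j$ and $a^{\underline j}$, and $\gamma_j=(1/2)_j/j!$, so that $\gamma_j\geq1/(2\sqrt j)$ for $j\geq1$. The number of patterns of $N$ photons in $R$ modes is $D_N(R)=(R)_N/N!$. For $R=m$ we write $D_N$, and we call the set of patterns $\Delta_N$. For a function $f$ on $\Delta_N$, set
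\[
\|f\|_1=\sum_x|f(x)|,\qquad \|f\|^2=D_N\sum_x|f(x)|^2,\qquad\text{so that }\|f\|_1\leq\|f\|.
\]
The geometric law on $\N$ with mean $\xi$ is $\geo_\xi$, and $S(\xi)=(1+\xi)\log(1+\xi)-\xi\log\xi$ is its entropy. By Stirling's formula, uniformly in real $R\geq1$,
\begin{equation}\label{stirling}
D_N(R)=\exp\big(R\,S(N/R)+O(\log(N+2))\big).
\end{equation}
Hence a uniform pattern of $\Delta_N$, $N\leq n$, consists of independent variables of law $\geo_\mu$, $\mu=N/m$, conditioned on an event of probability $n^{-O(1)}$. For $N\asymp n$, call $x\in\Delta_N$ \emph{typical} if $\max_ix_i\leq\log^2n$ and if, for each $c\geq1$, the number of $i$ with $x_i=c$ is within $\sqrt n\log n$ of $m\geo_\mu(c)$. By Bernstein's inequality, a negligible proportion of patterns are atypical. Typical patterns satisfy
\begin{equation}\label{typical}
\sum_ix_i^2=N(1+2\mu)+O^*(\sqrt n),\qquad\sum_ix_i^9\ll n.
\end{equation}

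\section{Overview of the proof of Theorem \ref{main}}

There are two tasks: (i) to approximate $p^{(k)}$ in $L^1$ by a polynomial of degree at most $n^{0.45}$; (ii) to evaluate this polynomial in polynomial time. We first set up the expansion.

\subsection{Degrees and second moments.}
Let $|x\rangle$, $x\in\Delta_N$, be the usual orthonormal basis of $\Sym^N\C^m$. Let $a_i$ be the annihilation operators, and $\Gamma(g)$ the action of a matrix $g$ on symmetric tensors. For a symmetric matrix $A$ and even $N$, the $N$-photon part of $\exp(\frac12\sum A_{ij}a_i^*a_j^*)|0\rangle$ has squared norm
\begin{equation}\label{gauss}
[s^{N/2}]\det(1-sAA^*)^{-1/2}=[s^{N/2}]\exp\Big(\sum_{d\geq1}\frac{s^d}{2d}\tr(AA^*)^d\Big),
\end{equation}
and $\Gamma(g)$ replaces $A$ by $gAg^{\mathsf T}$. Let $\Phi$ be the normalised $n$-photon part for $A=1$, and let $\Psi=\Gamma(U)\Phi$. Then $p(x)=|\langle x|\Psi\rangle|^2$.

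The maps $L_-X=\sum a_iXa_i^*$ and $L_+X=\sum a_i^*Xa_i$ are adjoint to each other. They commute with conjugation by $U(m)$ and with taking the diagonal part, and $[L_-,L_+]=2N+m$ on $\End\Sym^N\C^m$. This space is the orthogonal sum of subspaces $\cV_0,\dots,\cV_N$, where $\cV_j$ is the image under $L_+^{N-j}$ of the kernel of $L_-$ in $\End\Sym^j\C^m$. The $\cV_j$ are irreducible and pairwise non-isomorphic, of dimension $D_j^2-D_{j-1}^2$, and
\begin{equation}\label{updown}
L_+L_-=(N-j)(N+j+m-1)\quad\text{on }\cV_j.
\end{equation}
This decomposition is classical; it was applied to boson sampling in \cite{Mhiri}.

We identify functions on $\Delta_N$ with diagonal operators, so that
\[
L_-f(x)=\sum_i(x_i+1)f(x+e_i),\qquad L_+f(x)=\sum_ix_if(x-e_i).
\]
The functions in $\cV_j$ form a space $\cH_j$ of dimension $D_j-D_{j-1}$, which is $\gg D_j$ for $j\leq n$. We call the projection $f_j$ of $f$ on $\cH_j$ its component of \emph{degree} $j$. We shall use four facts.
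\begin{itemize}
\item[(F1)] For $h$ on $\Delta_j$ we have $L_+^{N-j}h(x)=(N-j)!\sum_y\binom xyh(y)$, where $\binom xy=\prod_i\binom{x_i}{y_i}$. So $\cH_0\oplus\dots\oplus\cH_j$ consists of the polynomials of degree at most $j$.
\item[(F2)] Deleting a random photon is the map $L_-/N$. It preserves degrees and multiplies $\|f_j\|^2$ by $\frac{(N-j)(N+j+m-1)}{N(N+m-1)}\leq1$.
\item[(F3)] The operator $\cC=N(N+m-1)-L_+L_-$ equals $j(j+m-1)$ on $\cV_j$, and it commutes with $L_\pm$. Since $L_+L_-/(N(N+m-1))$ is doubly stochastic, $e^{-s\cC}$ is a contraction for $\|\cdot\|_1$ when $s\geq0$.
\item[(F4)] By Schur's lemma, the matrix $\E[p_j(x)p_j(x')]$ is a multiple of the orthogonal projection on $\cH_j$. The same is true for $p^{(k)}$.
\end{itemize}

\begin{lemma}\label{collision}
We have $\E\|p^{(k)}\|^2\leq\E\|p\|^2\leq\sqrt{2n}$.
\end{lemma}

\begin{proof}
The first inequality is (F2). Let $\rho_j$ be the component of $\rho=|\Phi\rangle\langle\Phi|$ in $\cV_j$. By Schur's lemma,
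\[
\E\|p_j\|^2=D_n\|\rho_j\|_{\rm HS}^2\frac{\dim\cH_j}{\dim\cV_j}=\frac{D_n\|\rho_j\|_{\rm HS}^2}{D_j+D_{j-1}}.
\]
Associate with an operator $X$ the function $D_n\langle\phi^{\otimes n}|X|\phi^{\otimes n}\rangle$ of a uniform unit vector $\phi\in\C^m$. For $X\in\cV_j$ this is a spherical harmonic of bidegree $(j,j)$, with mean square $D_n\|X\|_{\rm HS}^2\,n^{\underline j}/(m+n)_j$. By irreducibility, it suffices to check this on $X=(a_1^*a_2)^j$.

Put $M=n/2$ and $b=(m-1)/2$. The function associated with $\rho$ is $t^M/\E\,t^M$, where $t=|\sum\phi_i^2|^2$ has the law ${\rm Beta}(1,b)$. Its harmonic components vanish for odd $j$, and for $j=2i$ they are its projections on the Jacobi polynomials of degree $i$ in $t$. By Rodrigues' formula, the $i$-th projection has mean square
\[
\Big(\frac{M^{\underline i}\,(b)_i}{(M+b+1)_i\,i!}\Big)^2\,\frac{b+2i}{b}.
\]
Using $(2a)_{2i}=4^i(a)_i(a+\frac12)_i$, we obtain
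\begin{equation}\label{weights}
\E\|p_{2i}\|^2=\frac{(M+b+\frac12)_i}{(M+b+1)_i}\cdot\frac{(b)_i}{(b+\frac12)_i}\cdot\frac{\gamma_i\gamma_{M-i}}{\gamma_M}.
\end{equation}
The first two factors are at most $1$, and $\sum_i\gamma_i\gamma_{M-i}=1$.
\end{proof}

\subsection{The sampling criterion.}
Thanks to Lemma \ref{collision}, rejection sampling turns any approximation in $L^1$ into a sampler.

\begin{lemma}[Rejection sampling]\label{reject}
Let $f$ be a probability law on $\Delta_N$, $\tilde f$ a real function and $M\geq1$ an integer. With at most $M^2$ evaluations of $\tilde f$ at uniform patterns, one can sample a law $q$ such that
\[
\TV(q,f)\leq2\|f-\tilde f\|_1+2\|f\|^2/M+e^{-M/2}.
\]
\end{lemma}

\begin{proof}
Let $g$ be $\tilde f$ truncated to $[0,M/D_N]$. Then $\|f-g\|_1\leq\delta:=\|f-\tilde f\|_1+\|f\|^2/M$, and we may assume $\delta\leq1/2$. Propose a uniform $x$ and accept it with probability $D_Ng(x)/M$. Each trial succeeds with probability at least $1/(2M)$. An accepted pattern has law $g/\|g\|_1$, which is within distance $\delta$ of $f$.
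\end{proof}

\subsection{Structure of the proof.}
From now on $\ell=100k$. Tasks (i) and (ii) correspond to the following two propositions.

\begin{proposition}\label{high}
For every $\eps>0$,
\[
\E\big\|\big(1-e^{-\cC/(mn^{0.4})}\big)^\ell p^{(k)}\big\|_1\ll n^{\frac14-\frac k3+\eps}.
\]
\end{proposition}

\begin{proposition}\label{low}
For each $j\leq n^{0.45}$ there is a function $\tilde p_j$, which can be evaluated in time $m^{O(1)}n^{O(k)}$, such that $\E\|p^{(k)}_j-\tilde p_j\|_1\ll n^{-2k}$.
\end{proposition}

To deduce the theorem, set
\[
\tilde p=\sum_{j\leq n^{0.45}}\varphi_j\,\tilde p_j,\qquad\varphi_j=1-\big(1-e^{-j(j+m-1)/(mn^{0.4})}\big)^\ell.
\]
We have $0\leq\varphi_j\leq\min(1,\ell e^{-j/n^{0.4}})$, so $\E\|\sum_{j>n^{0.45}}\varphi_jp_j^{(k)}\|$ is negligible by Lemma \ref{collision}. The two propositions then give $\E\|p^{(k)}-\tilde p\|_1\ll n^{1/4-k/3+\eps}$. Lemma \ref{reject} with $M=n^k$ proves Theorem \ref{main}.

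Proposition \ref{low} is proved in Section 3, by comparison with a determinant. Proposition \ref{high} is the harder of the two. Indeed, (\ref{weights}) and (F2) show that the degrees between $n/3$ and $2n/3$ contribute $\asymp\sqrt n$ to $\E\|p^{(k)}\|^2$. In Section 4 we reduce the proposition to a statement about a small set of modes. In Section 5 we prove that statement by computing a second moment on an event defined by the singular values of a weighted submatrix of $B$. Conditioning on a spectrum to handle a critical second moment, and the exponent $1/3$, have a precedent in the work of Du and Huang \cite{DH} on the Sherrington--Kirkpatrick model.

\section{Evaluating the low degrees}

Here we prove Proposition \ref{low}. Put $N=n-k$, $\mu=N/m$ and $v=N(1+\mu)$. The component of degree $0$ is $1/D_N$, so let $1\leq j\leq n^{0.45}$. By (F1), $p_j^{(k)}(x)=\sum_{y\in\Delta_j}\binom xyh(y)$ for some $h$ with $L_-h=0$. By (\ref{updown}),
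\begin{equation}\label{hnorm}
\|p_j^{(k)}\|^2=D_N^2\,\frac{N^{\underline j}(m+N)_j}{(m)_{2j}}\sum_yh(y)^2\asymp D_N^2\Big(\frac vm\Big)^j\sum_yh(y)^2.
\end{equation}
Introduce the Meixner polynomials $M_d(a)=\sum_{e\leq d}\binom de(-\mu)^{d-e}\binom ae$. Since $L_-h=0$, we have $\sum_y\binom yeh(y)=0$ for every pattern $e$ with fewer than $j$ photons. Therefore
\[
p_j^{(k)}(x)=\sum_yh(y)\prod_iM_{y_i}(x_i).
\]
Write $M_d(a)=(a-\mu)^d+\delta_d(a)$, and note that $\delta_d(a)=0$ if $d\leq1$ or $a=0$. Expanding the product gives
\begin{equation}\label{expand}
\prod_iM_{y_i}(x_i)=\sum_{|I|\leq\ell}\ \prod_{i\in I}\delta_{y_i}(x_i)\prod_{i\notin I}(x_i-\mu)^{y_i}+e_x(y),
\end{equation}
where $I$ runs over sets of modes occupied by $x$, and $e_x(y)$ collects the terms with $|I|>\ell$. We define $\tilde p_j(x)$ by dropping $e_x(y)$ if $x$ is typical, and we set $\tilde p_j(x)=0$ otherwise. Two lemmas are needed.

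\begin{lemma}\label{genfun}
The polynomial $\hat h(z)=\sum_yh(y)z^y$ can be evaluated at any $z\in\C^m$ in time $(mn)^{O(1)}$.
\end{lemma}

\begin{lemma}\label{remainder}
For typical $x$, we have $\sum_ye_x(y)^2\ll n^{1/2-\ell/20}\,v^j/j!$.
\end{lemma}

Granting these, the term of $\tilde p_j(x)$ indexed by $I$ is obtained by interpolating $\hat h$ in the variables $z_i$, $i\in I$, with $z_i=x_i-\mu$ for the other $i$. This takes at most $(j+1)^\ell$ evaluations, and there are at most $(N+1)^\ell$ sets $I$. As for the error, (F4) gives
\[
\E\Big|\sum_yh(y)e_x(y)\Big|^2\leq\frac{\E\sum_yh(y)^2}{\dim\cH_j}\sum_ye_x(y)^2.
\]
We have $\dim\cH_j\gg m^j/j!$. By (\ref{hnorm}) and Lemmas \ref{collision} and \ref{remainder}, the right side is $\ll D_N^{-2}n^{1-5k}$ for typical $x$. So typical patterns contribute $O(n^{1/2-5k/2})$ to the expected $L^1$ error. Atypical patterns contribute a negligible amount, by the Cauchy--Schwarz inequality. Proposition \ref{low} follows.

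\begin{proof}[Proof of Lemma \ref{genfun}]
On $\Delta_j$, the operator $L_+^aL_-^a$ acts on each degree by a scalar given by (\ref{updown}), which is nonzero exactly for degrees at most $j-a$. Solving a triangular system thus expresses the projection on $\cH_j$ in terms of these operators. Hence $h$ is a computable linear combination of the functions $L_+^aL_-^{n-j+a}p$, $0\leq a\leq j$.

On generating polynomials, $L_-=\sum\partial_i$ and $L_+=\sum(z_i^2\partial_i+z_i)$. So the generating polynomial of $L_+^aL_-^bp/(a!\,b!)$ is the coefficient of $s^at^b$ in
\[
\prod_i(1-sz_i)^{-1}\cdot\hat p\Big(t+\frac{z_1}{1-sz_1},\dots,t+\frac{z_m}{1-sz_m}\Big).
\]
Finally, $\nu_n\hat p(z)$ is given by (\ref{gauss}) with $AA^*$ replaced by $ZBZ\bar B$, where $Z=\diag(z)$. All of this can be computed with power series in three variables, truncated at order $n$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{remainder}]
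Both $|M_d(a)|$ and $|a-\mu|^d$ are at most $(a+\mu)^d$. Hence
\[
|e_x(y)|\leq\prod_{y_i=1}|x_i-\mu|\prod_{y_i\geq2}3(x_i+\mu)^{y_i},
\]
and $e_x(y)=0$ unless $y_i\geq2$ for more than $\ell$ indices. With $s=j/v$ and $w=n^{1/20}$, it follows that
\[
\sum_ye_x(y)^2\leq s^{-j}w^{-\ell}\prod_i\Big(1+s(x_i-\mu)^2+9w\sum_{d\geq2}s^d(x_i+\mu)^{2d}\Big).
\]
By (\ref{typical}), $\sum(x_i-\mu)^2=v+O^*(\sqrt n)$. The product is therefore at most $\exp(j+O^*(j/\sqrt n+wj^2/n))\ll e^j$, and Stirling's formula finishes the proof.
\end{proof}

\section{The contribution of high degrees}

We turn to Proposition \ref{high}, and fix $0<\eps\leq1/200$. Let $Y$ be a set of $R_0\asymp mn^{-1/3}$ modes. We write patterns as $(x,y)$, with $y$ inside $Y$ and $x$ outside. For given $x$, the function $p_x(y)=p(x,y)$ is defined on patterns of $N_0=n-\sum x_i$ photons in $R_0$ modes, and the definitions of Section 2 apply to it. We speak of \emph{local} degrees, and denote the local versions of $L_-$ and $\cC$ by $L_Y$ and $\cC_Y$. Set
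\[
\pi(x)=\E\|p_x\|_1=\frac{D_{N_0}(R_0)}{D_n}.
\]
Then $\pi$ is a probability law, and
\begin{equation}\label{fibres}
\sum_x\frac{\E\|p_x\|^2}{\pi(x)}=\E\|p\|^2\leq\sqrt{2n}.
\end{equation}
Call $x$ \emph{regular} if it is the restriction of a typical pattern of $\Delta_n$ and $N_0$ is within a factor $2$ of $nR_0/m$. In that case $N_0\asymp n^{2/3}$ and $N_0\ll R_0$. The other $x$ have negligible total mass under $\pi$.

Let $p_x^{\rm mid}$ be the part of $p_x$ with local degrees in $[n^{3\eps},N_0-n^{3\eps}]$, and let
\[
\chi_Y=1-\big(1-e^{-\cC_Y/(R_0n^{4\eps})}\big)^{\lceil k/\eps\rceil},\qquad j_0=n^{1/3+6\eps}.
\]
The first lemma below says that middle local degrees may be ignored. The second says that a low local degree forces a low degree.

\begin{lemma}\label{middle}
There are events $G_x$, empty unless $x$ is regular, such that
\[
\sum_x\E\big[\|p_x\|_1\one_{G_x^c}\big]\qquad\text{and}\qquad\sum_x\E\big[\|p_x^{\rm mid}\|\one_{G_x}\big]
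\]
are negligible.
\end{lemma}

\begin{lemma}\label{localglobal}
The quantity $\E\|\chi_Yp_j\|^2$ is negligible, uniformly in $j>j_0$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{high}]
On $G_x^c$ we use the bound $\|L_Y^k(1-\chi_Y)p_x\|_1\ll n^k\|p_x\|_1$, which follows from (F3). On $G_x$ we split according to the local degree. Below $n^{3\eps}$, the operator $1-\chi_Y$ is $O(n^{-k})$. Above $N_0-n^{3\eps}$, each deletion multiplies the squared norm by $O(n^{3\eps}/N_0)$, by (F2). Thus
\[
\|L_Y^k(1-\chi_Y)p_x\|_1\ll N_0^k\Big((n^{3\eps}/N_0)^{k/2}\|p_x\|+\|p_x^{\rm mid}\|\Big).
\]
By (\ref{fibres}), $\sum_x\E\|p_x\|\ll n^{1/4}$. Writing $p_{\leq j_0}=\sum_{j\leq j_0}p_j$, the two lemmas now give
\begin{equation}\label{oneY}
\E\big\|L_Y^kp-L_Y^k\chi_Yp_{\leq j_0}\big\|_1\ll n^{\frac14+\frac k3+2k\eps}.
\end{equation}

Split the modes into $\lceil n^{1/3}\rceil$ blocks of nearly equal size. Then $L_-$ is the sum of the commuting operators attached to the blocks, and each monomial in the expansion of $L_-^k$ involves at most $k$ blocks. By inclusion--exclusion, $L_-^k$ is a sum of $O(n^{k/3})$ terms $\pm L_Y^k$, where each $Y$ is a union of at most $k$ blocks. As $p^{(k)}=L_-^kp/n^{\underline k}$, we deduce from (\ref{oneY}) that
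\begin{equation}\label{approx}
\E\|p^{(k)}-f\|_1\ll n^{\frac14-\frac k3+2k\eps},\qquad\text{where }f=\frac1{n^{\underline k}}\sum_Y\pm L_Y^k\chi_Yp_{\leq j_0}.
\end{equation}
The operator $\cC_Y$ commutes with the parts of $L_\pm$ inside and outside $Y$, so $\chi_Y$ preserves degrees. By (F1), $L_Y$ raises the degree by at most one. Hence $f$ has degree at most $j_0+k$. Also $\|f\|\ll n^{k/3}\|p\|$, because $|L_Yg|\leq L_-|g|$ for any $g$. Consequently,
\[
\E\big\|\big(1-e^{-\cC/(mn^{0.4})}\big)^\ell f\big\|\ll(j_0/n^{0.4})^\ell\,n^{\frac k3+\frac14}\ll n^{-k}.
\]
The same operator multiplies $\|p^{(k)}-f\|_1$ by at most $2^\ell$. Since $\eps$ is arbitrarily small, (\ref{approx}) proves the proposition.
\end{proof}

\begin{proof}[Proof of Lemma \ref{localglobal}]
Let $Q$ be the projection on local degrees at most $l=\lfloor n^{5\eps}\rfloor$. Outside its range $\chi_Y$ is negligible. By (F4) and Lemma \ref{collision}, it suffices to show that $\tr(Q|_{\cH_j})/D_j$ is negligible. Since $Q$ commutes with $L_+$, this trace is at most the trace of $Q$ on all functions on $\Delta_j$, which is
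\[
\sum_aD_{\min(a,l)}(R_0)\,D_{j-a}(m-R_0)=D_j\,\E\Big[\frac{D_{\min(a,l)}(R_0)}{D_a(R_0)}\Big].
\]
On the right, $a$ is the number of photons in $Y$ for a uniform pattern of $\Delta_j$. Its mean is $\gg n^{6\eps}$, so by Chernoff's bound $a\geq2l$ except with negligible probability. For $a\geq2l$ the ratio is at most $2^{-l}$, because $R_0\geq2l+2$.
\end{proof}

\section{The middle degrees}

It remains to prove Lemma \ref{middle}. From here on $\mu=n/m$.

\subsection{Two copies and their spin.}
Consider $N\leq n$ photons in $R$ modes. By $(GL_R,GL_2)$ duality \cite{GW}, the space $\Sym^N\C^R\otimes\Sym^N\C^R$ is the sum, without multiplicity, of the representations of $U(R)$ with highest weights $(N+J,N-J)$. The integer $J$ is the spin for the group $SU(2)$ which mixes the two copies. This decomposition is used for second moments in \cite{KKZO}. Let $\Pi_J$ be the projection on spin $J$. Its rank is
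\[
d_J=\frac{(2J+1)\,(R)_{N+J}\,(R-1)_{N-J}}{(N+J+1)!\,(N-J)!},
\]
and $\Pi_J\psi^{\otimes2}=0$ unless $N-J$ is even. Define the increasing function
\[
\tau_{N,R}(J)=R\Big(2S\Big(\frac NR\Big)-S\Big(\frac{N+J}R\Big)-S\Big(\frac{N-J}R\Big)\Big).
\]
Its Taylor series and (\ref{stirling}) give
\begin{equation}\label{tau}
0\leq\tau_{N,R}(J)-\frac{J^2}{N(1+N/R)}\leq\frac{J^4}{N^3},\qquad d_J=D_N(R)^2e^{-\tau_{N,R}(J)+O(\log n)}\ \text{ if }d_J\neq0.
\end{equation}

In a single mode, $|c\rangle^{\otimes2}$ is the vector of weight zero and spin $c$. Its diagonal matrix coefficient is the Legendre polynomial $P_c$. Thus, for every pattern $y$,
\begin{equation}\label{legendre}
\sum_J\big\|\Pi_J|y\rangle^{\otimes2}\big\|^2P_J(t)=\prod_iP_{y_i}(t).
\end{equation}
Since $\sum_cP_c(t)s^c=(1-2ts+s^2)^{-1/2}$, the sum of (\ref{legendre}) over $y$ is the Gegenbauer polynomial
\[
C_N^{(R/2)}(t)=\sum_{J=N-2i}(2J+1)\frac{(\frac{R-1}2)_i\,(\frac R2)_{N-i}}{i!\,(\frac32)_{N-i}}P_J(t);
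\]
see \cite[\S18.18]{DLMF}. Dividing the coefficients by $d_J$, we find for $R\geq2$ that the average of $D_N(R)\sum_y(|y\rangle\langle y|)^{\otimes2}$ under $U(R)$ is $\sum_JK(J)\Pi_J$. Here $K(J)=0$ if $N-J$ is odd, and for $J=N-2i$,
\begin{equation}\label{kernel}
K(J)=D_N(R)\frac{(N-i)!\,(\frac12)_i}{(\frac{R+1}2)_{N-i}\,(\frac R2)_i}=e^{\frac12\tau_{N,R}(J)+O(\log n)}.
\end{equation}

Now let $x$ be regular, and take $(N,R)=(N_0,R_0)$. We have $p_x(y)=|\langle y|\psi_x\rangle|^2$, where $\psi_x=\langle x|\Psi\rangle\in\Sym^{N_0}\C^{Y}$. Put $\cA=\cC_Y/(N_0(N_0+R_0-1))$. Applied to the first copy, $\cA$ preserves the space of invariant operators $\sum f(J)\Pi_J$, so it acts on functions of $J$. Set $\varrho=n^{1/3+\eps}$. We treat small and large spins separately.

\begin{lemma}\label{small}
Fix $d\geq1$, and let $N_0-J$ be even. Then $\big((\cA-\cA^2)^dK\big)(J)$ is $O\big((\varrho/N_0)^{2d}K(J)\big)$ for $J\leq\varrho$, and $O\big(n^{O(d)}K(J)\big)$ for all $J$.
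\end{lemma}

\begin{lemma}\label{large}
There are events $G_x$, invariant under left multiplication of $U$ by unitary matrices on $Y$ and empty unless $x$ is regular, such that $\sum_x\E[\|p_x\|_1\one_{G_x^c}]$ is negligible and
\begin{equation}\label{largesum}
\frac1{\pi(x)^2}\sum_{J>\varrho}K(J)\,\E\big[\|\Pi_J\psi_x^{\otimes2}\|^2\one_{G_x}\big]
\end{equation}
is negligible uniformly in $x$.
\end{lemma}

These imply Lemma \ref{middle}. Indeed, $\cA-\cA^2$ is nonnegative, and it is $\gg n^{3\eps}/N_0$ on the middle degrees. Averaging over the unitary group of $Y$ gives
\[
\E\big[\|p_x^{\rm mid}\|^2\one_{G_x}\big]\ll\Big(\frac{N_0}{n^{3\eps}}\Big)^d\sum_J\big((\cA-\cA^2)^dK\big)(J)\,\E\big[\|\Pi_J\psi_x^{\otimes2}\|^2\one_{G_x}\big].
\]
We have $\varrho^2/N_0\asymp n^{2\eps}$ and $\sum_JK(J)\,\E\|\Pi_J\psi_x^{\otimes2}\|^2=\E\|p_x\|^2$. So the right side is $O(n^{-\eps d}\,\E\|p_x\|^2)$, plus a negligible multiple of $\pi(x)^2$. Sum the square roots over $x$, using (\ref{fibres}), and recall that $d$ is arbitrary.

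\subsection{Small spins.}
We drop the subscripts from $N_0$ and $R_0$ in this subsection.

\begin{proof}[Proof of Lemma \ref{small}]
We first compute $\cA$. By Pieri's rule, deleting a photon from the first copy sends $\Pi_J/d_J$ to a mixture of the normalised projections with spins $J\pm\frac12$. The mean of a transposition of two photons from different copies is unchanged by the deletion. It equals $(J(J+1)-N)/N^2$ before, and $((J'+\frac12)^2-N)/(N(N-1))$ on spin $J'$ afterwards. So the weights of the mixture are
\[
\frac{(J+1)(N-J)}{N(2J+1)}\ \text{ for }J+\tfrac12,\qquad\frac{J(N+J+1)}{N(2J+1)}\ \text{ for }J-\tfrac12.
\]
The map $1-\cA$ is this step followed by its time reversal with respect to the measure $(d_J)$. The reversed step goes from $J+\frac12$ to $J+1$ with probability $(R+N+J)/(2(R+N-1))$. Hence
\begin{equation}\label{difference}
\cA f(J)=\beta(J)\big(f(J)-f(J+1)\big)+\beta(-1-J)\big(f(J)-f(J-1)\big),
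\end{equation}
where
\[
\beta(J)=\frac{(J+1)(N-J)(R+N+J)}{2(2J+1)\,N(R+N-1)}.
\]
The increments of $\tau_{N,R}$ are $O(\log n)$, so (\ref{kernel}) gives the second claim. A direct calculation from (\ref{difference}) also shows that
\begin{equation}\label{alternate}
(1-\cA)\big((-1)^Jf\big)=(-1)^J\Big(\cA f+\frac{J(J+1)-N}{N(R+N-1)}f\Big).
\end{equation}

By (\ref{kernel}), $K(J)=(1+(-1)^{N-J})\alpha(J)$, where $\alpha$ is a positive multiple of the following quotient of Gamma functions:
\[
\frac{\Gamma(\frac{N+J+2}2)\,\Gamma(\frac{N-J+1}2)}{\Gamma(\frac{R+N+J+1}2)\,\Gamma(\frac{R+N-J}2)}.
\]
In the variable $w=J+\frac12$, this is even, holomorphic and nonzero on $|w|\leq N/2$. There $(\log\alpha)''\ll1/N$, and so $(\log\alpha)'\ll|w|/N$.

Suppose that $f$ is even and holomorphic, with $|f|\leq|\alpha|$, on a disc $|w|\leq\varrho'$ with $\varrho'\asymp\varrho$. Recall that $\sqrt N\leq\varrho=o(N)$. Within distance $1$ of the circle $|w|=\varrho'/2$, Cauchy's estimates for $f/\alpha$ give $f'\ll(\varrho/N)|\alpha|$ and $f''\ll(\varrho/N)^2|\alpha|$. On that circle both coefficients in (\ref{difference}) are $\frac14+O(\varrho/N)$, so
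\[
\cA f\ll(\varrho/N)^2|\alpha|.
\]
The function $\cA f$ is even, so its possible simple pole at $w=0$ is absent. By the maximum principle the bound holds inside the circle too.

By (\ref{alternate}), $1-\cA$ gains the same factor $(\varrho/N)^2$ on $(-1)^Jf$. Thus $\cA(1-\cA)$ gains this factor on each of the two parts of $K$, at the cost of dividing the radius by $4$. Starting from the radius $4^{d+1}\varrho$ proves the first claim.
\end{proof}

\subsection{The event $G_x$.}
Fix a regular $x$. We group the modes into \emph{bins}. Bin $0$ is $Y$, and for $c\geq1$ bin $c$ consists of the $R_c$ modes outside $Y$ with $x_i=c$, which hold $N_c=cR_c$ photons. Bins with $R_c=0$ are discarded, so at most $1+\log^2n$ remain. Let $\xi_i=N_c/R_c$ for $i$ in bin $c$, and $\xi_i=0$ for the other modes. By (\ref{typical}),
\begin{equation}\label{xi}
\sum_i\xi_i=n,\qquad\sum_i\xi_i^2=n(1+2\mu)+O^*(n^{2/3}).
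\end{equation}
Put $t_i=\xi_i/(1+\xi_i)$, $T=\diag(t_i)$ and $A=T^{1/2}BT^{1/2}$. For even $N\leq2n$, define
\[
H_N=\frac{D_n}{\nu_n}\Big(\frac{1+\mu}\mu\Big)^{\frac{N-n}2}\prod_i(1-t_i)\cdot[s^{N/2}]\det(1-sAA^*)^{-1/2}.
\]
With $a=2\lceil n^{2/3}\rceil$, we let $G_x$ be the event that
\begin{equation}\label{good}
H_n\geq e^{-\log^4n}\qquad\text{and}\qquad H_N\leq e^{\log^4n}\,\E H_N\ \text{ for all even }N\leq n+a.
\end{equation}
It is invariant under the group $\mathcal K=\prod_cU(R_c)$ of unitary matrices acting within the bins.

The second condition fails with negligible probability, by Markov's inequality. Its failure therefore contributes negligibly to $\sum_x\E[\|p_x\|_1\one_{G_x^c}]$, by (\ref{fibres}) and the Cauchy--Schwarz inequality. For the first condition, let $\Psi'$ be the part of $\Psi$ with $N_c$ photons in each bin $c$. The average of $\|p_x\|_1/\pi(x)$ over $\mathcal K$ is
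\[
\frac{D_n\|\Psi'\|^2}{\prod_cD_{N_c}(R_c)}\leq e^{O(\log^3n)}D_n\prod_i(1-t_i)\,\langle\Psi|\Gamma(T)|\Psi\rangle=e^{O(\log^3n)}H_n,
\]
by (\ref{stirling}). This is negligible when the first condition fails. The first assertion of Lemma \ref{large} follows.

For the second assertion, let $\bJ=(J_c)$ be a choice of spin in each bin. Let $\Pi_\bJ$ be the tensor product of the projections $\Pi_{J_c}$, with the vacuum on the modes outside the bins. Write
\[
u=\frac1n\sum_cJ_c\in[0,1],\qquad\tau_c=\tau_{N_c,R_c}(J_c),\qquad Z_\bJ=\frac{D_n^2\,\|\Pi_\bJ\Psi^{\otimes2}\|^2}{\prod_cD_{N_c}(R_c)^2}.
\]
Finally, define $I_\mu$ on $[-1,1]$ by $I_\mu(0)=I_\mu'(0)=0$ and
\[
I_\mu''(1-y)=\frac1{y(1+(1+2\mu)y)}-\frac1{2y(1+\mu y)}=\frac{1-y}{2y(1+\mu y)(1+(1+2\mu)y)}.
\]
On $[0,1]$ this function is convex, and $I_\mu(u)\gg u^3$.

\begin{proposition}\label{twobounds}
We have
\begin{equation}\label{annealed}
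\log\E Z_\bJ\leq\tfrac12\tau_{n,m}(un)-\sum_c\tau_c+O^*(1).
\end{equation}
Moreover, for each fixed $0<\delta<1$, on the event $G_x$,
\begin{equation}\label{quenched}
\log Z_\bJ\leq-(1-\delta)\,nI_\mu(u)+O^*(1).
\end{equation}
\end{proposition}

\begin{proof}
For the whole system of $n$ photons in $m$ modes, Lemma \ref{collision} reads $\sum_JK(J)\|\Pi_J\Phi^{\otimes2}\|^2\leq\sqrt{2n}$. By (\ref{tau}) and (\ref{kernel}), the eigenvalue of $\E(|\Psi\rangle\langle\Psi|)^{\otimes2}$ on spin $J$ is then
\[
\|\Pi_J\Phi^{\otimes2}\|^2/d_J\leq D_n^{-2}e^{\frac12\tau_{n,m}(J)+O(\log n)}.
\]
The range of $\Pi_\bJ$ only involves total spins at most $un$, and its dimension is given by (\ref{tau}). This proves (\ref{annealed}). The proof of (\ref{quenched}) has three steps.

\emph{Step 1: the mean of $H_N$.} Let $\Sigma$ be a sum of independent variables with laws $\geo_{\xi_i}$. By (\ref{gauss}) and Schur's lemma, the coefficient in the definition of $H_N$ has mean $(\nu_N/D_N)\tr(\Gamma(T)|_{\Sym^N})$. Since $\nu_N=D_{N/2}(m/2)$, formula (\ref{stirling}) gives, for $N=n(1-v)$,
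\[
\E H_N=\Proba(\Sigma=N)\,e^{nF(v)+O(\log n)},\qquad F(0)=F'(0)=0,\quad F''(1-y)=\frac1{2y(1+\mu y)}.
\]
By (\ref{xi}), $\Sigma$ has mean $n$ and variance $2n(1+\mu)+O^*(n^{2/3})$. If $n\leq N\leq n+a$, Chernoff's bound gives $\log\Proba(\Sigma=N)\leq-nv^2/(4(1+\mu))+O^*(1)$, and hence $\log\E H_N\leq O^*(1)$.

Now let $N\leq n$ and $0\leq w\leq1$. The function $\xi\mapsto\xi^{-1}\log(1+\xi w)=\int_0^w(1+\xi s)^{-1}ds$ is convex, with derivative $O(w^2)$. Jensen's inequality with weights $\xi_i/n$ gives, for $\bar\xi=1+2\mu$,
\[
\Proba(\Sigma=N)\leq(1-w)^{-N}\prod_i(1+\xi_iw)^{-1}\leq(1-w)^{-N}(1+\bar\xi w)^{-n/\bar\xi}e^{O^*(n^{2/3}w^2)}.
\]
Choose $w=v/(1+\bar\xi(1-v))\leq v$. The first two factors on the right then multiply to $e^{-n(I_\mu(v)+F(v))}$, so
\[
\log\E H_{n(1-v)}\leq-nI_\mu(v)+O^*(1+n^{2/3}v^2)\qquad(0\leq v\leq1).
\]

\emph{Step 2: beyond $n+a$.} Let $\lambda_1\geq\lambda_2\geq\dots$ be the eigenvalues of $AA^*$, padded with zeros. Coefficient by coefficient,
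\[
(1-s\lambda_1)^{-1/2}\prod_{i\geq1}(1-s\lambda_{2i+1})^{-1}\leq\det(1-sAA^*)^{-1/2}\leq\prod_{i\geq0}(1-s\lambda_{2i+1})^{-1}.
\]
The coefficients on the right form a log-concave sequence, being a convolution of geometric sequences. The coefficient of $s^M$ on the left is at least $\gamma_M$ times that on the right. So $(H_N)$ is within a factor $O(\sqrt n)$ of a log-concave sequence. On $G_x$, the lower bound for $H_n$ and the upper bound for $H_{n+a}$ therefore give $\log H_N\leq O^*((N-n)/a)$ for $N\geq n+a$. Together with Step 1, this shows that on $G_x$
\begin{equation}\label{product}
\log\big(H_{n(1+v)}H_{n(1-v)}\big)\leq-nI_\mu(v)+O^*(1+n^{2/3}v^2)\leq-(1-\delta)nI_\mu(v)+O^*(1)
\end{equation}
whenever $0\leq v\leq1$ and $nv$ is even.

\emph{Step 3: two copies.} Let $0<z\leq1$. For each bin choose a positive $2\times2$ matrix with eigenvalues $1$ and $z$. Let $g_i$ be the matrix of the bin containing $i$; outside the bins take $g_i=\diag(1,z)$. Consider the block matrix $A_s=\big(A_{ij}\,g_i^{s/2}(g_j^{\mathsf T})^{s/2}\big)_{i,j}$ and an integer $d\geq1$. If $\operatorname{Re}s=0$, then $A_s$ has the same operator norm as $A$. If $\operatorname{Re}s=d$, then
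\[
\|A_s\|_{\rm HS}^2=\sum_{i,j}|A_{ij}|^2\tr\big(g_i^d(g_j^{\mathsf T})^d\big)\leq(1+z^{2d})\|A\|_{\rm HS}^2.
\]
Both statements hold for every matrix $A$. Stein's complex interpolation between Schatten classes \cite{Simon}, applied to the maps $A\mapsto A_s$, yields
\begin{equation}\label{stein}
\tr(A_1A_1^*)^d\leq(1+z^{2d})\tr(AA^*)^d.
\end{equation}

Let $\Xi$ be the $2n$-photon part of the Gaussian vector on two copies with matrix $B\otimes1_2$. Then $\Pi_\bJ\Xi=\nu_n\Pi_\bJ\Psi^{\otimes2}$. With $g=\bigoplus_it_ig_i$, formulas (\ref{gauss}) and (\ref{stein}) give
\[
\langle\Xi|\Gamma(g)|\Xi\rangle\leq[s^n]\,\det(1-sAA^*)^{-1/2}\det(1-sz^2AA^*)^{-1/2}.
\]
Average over independent unitary conjugations of the $2\times2$ matrices. In each bin, the second quantisation of such a matrix becomes a nonnegative scalar on every isotypic component. On the component $(N_c+J_c,N_c-J_c)$, this scalar is a character divided by the dimension, and is at least $z^{N_c-J_c}/(2J_c+1)$. Normalising with (\ref{stirling}), we obtain
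\[
Z_\bJ\leq e^{O^*(1)}\sum_{|J|\leq n,\ J\text{ even}}H_{n+J}H_{n-J}\,z^{un-J}.
\]
Terms with $J<0$ are dominated by those with $J>0$. Insert (\ref{product}) and choose $z=e^{-(1-\delta)I_\mu'(u)}$, letting $z\to0$ if $u=1$. The convexity of $I_\mu$ gives (\ref{quenched}).
\end{proof}

\subsection{Large spins.}
We can now bound (\ref{largesum}), which is the last step.

\begin{proof}[End of the proof of Lemma \ref{large}]
For $c\geq1$ let $w_c=\|\Pi_{J_c}|c,\dots,c\rangle^{\otimes2}\|^2$. Averaging over $\mathcal K$ writes (\ref{largesum}) as a sum, over $\bJ$ with $J_0>\varrho$, of $e^{O^*(1)}$ terms
\[
\cT=K(J_0)\prod_{c\geq1}\frac{w_c\,D_{N_c}(R_c)^2}{d_{J_c}}\cdot\E[Z_\bJ\one_{G_x}].
\]
It suffices to show that $\log\cT\leq-n^\eps/2$ for each of them. By (\ref{tau}), (\ref{kernel}) and Proposition \ref{twobounds}, we have two bounds:
\begin{align}
\log\cT&\leq-\tfrac12\tau_0+\sum_{c\geq1}\log w_c+\tfrac12\tau_{n,m}(un)+O^*(1),\label{first}\\
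\log\cT&\leq\tfrac12\tau_0+\sum_{c\geq1}(\tau_c+\log w_c)-(1-\delta)nI_\mu(u)+O^*(1).\label{second}
\end{align}
Since $P_J(\cosh\theta)\geq\gamma_Je^{J\theta}$, formula (\ref{legendre}) gives, for $\theta\geq0$,
\begin{equation}\label{chernoff}
\log w_c\leq-\theta J_c+R_c\log P_c(\cosh\theta)+O(\log n).
\end{equation}
Let $f(\theta)\geq0$ be the logarithmic derivative of $P_c(\cosh\theta)$. Legendre's equation reads $f'+f^2+f\coth\theta=c(c+1)$, whence $(\theta f)'\leq c(c+1)\theta$ and $\log P_c(\cosh\theta)\leq c(c+1)\theta^2/4$. Optimising $\theta$, we get
\begin{equation}\label{subgauss}
\log w_c\leq-J_c^2/V_c+O(\log n),\qquad V_c=(c+1)N_c.
\end{equation}

\emph{Case 1: $u\leq u_0$, for a small constant $u_0$.} Put $V_0=2N_0(1+N_0/R_0)\asymp n^{2/3}$. By (\ref{xi}), $V=\sum_{c\geq0}V_c=2n(1+\mu)+O^*(n^{2/3})$. Let
\[
\kappa=\frac{un}V\asymp u,\qquad W=\sum_{c\geq0}V_c\Big(\frac{J_c}{V_c}-\kappa\Big)^2=\sum_{c\geq0}\frac{J_c^2}{V_c}-\frac{(un)^2}V.
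\]
When we insert (\ref{tau}) and (\ref{subgauss}) in (\ref{first}), the main quadratic terms cancel, leaving
\[
\log\cT\leq-W+nu^4+O^*(1+n^{2/3}u^2).
\]
We may therefore assume that
\begin{equation}\label{Wsmall}
W\leq nu^4+O^*(n^{2/3}u^2)+n^\eps.
\end{equation}
As $n^{2\eps}\ll J_0^2/V_0\ll W+n^{2/3}u^2$, this forces $u\geq n^{-1/3+2\eps/3}$.

Next we use (\ref{second}) with $\delta=1/2$. We have $\tau_0\ll W+n^{2/3}u^2$, and $\tau_c+\log w_c\leq J_c^4/N_c^3+O(\log n)$ for $c\geq1$. If $J_c\leq2\kappa V_c$ or $c>u^{-1/2}$, then $J_c^4/N_c^3\ll u^4c^8N_c$, and by (\ref{typical}) these bins contribute $O(nu^4)$ in total. For the other bins,
\[
\frac{J_c^4}{N_c^3}\leq\frac{J_c^2}{N_c}\leq4(c+1)V_c\Big(\frac{J_c}{V_c}-\kappa\Big)^2,
\]
so they contribute $O(W\min(u^{-1/2},\log^2n))$. With (\ref{Wsmall}) we obtain
\[
\log\cT\leq-\tfrac12nI_\mu(u)+O(nu^{7/2})+O^*(n^{2/3}u^2+n^\eps).
\]
If $u_0$ is small enough, the first term dominates. Since $nu^3\geq n^{2\eps}$, this case is settled.

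For $u>u_0$ we show that $\limsup n^{-1}\log\cT<0$ along every sequence of parameters. Passing to a subsequence, we may assume that $\mu$ and $u$ converge.

\emph{Case 2: $u>u_0$ and $\mu\to0$.} All but $o(n)$ of the photons lie in bin $1$. As $\tau_c\leq2N_c$ and $w_c\leq1$, the other bins contribute at most $o(n)$ to (\ref{second}). Optimising (\ref{chernoff}) with $P_1(t)=t$ gives
\[
\frac{\tau_1+\log w_1}n\leq2S(1)-\sum_\pm\Big(S(1\pm u)+\frac{1\pm u}2\log(1\pm u)\Big)+o(1)=I_0(u)+I_0(-u)+o(1).
\]
To check the equality, note that both main terms are even, vanish at $0$, and have the same second derivative. Hence
\[
n^{-1}\log\cT\leq\delta I_0(u)+I_0(-u)+o(1).
\]
Since $I_0''<0$ on $[-1,0)$, we have $I_0(-u)\leq I_0(-u_0)<0$. It remains to take $\delta$ small.

\emph{Case 3: $u>u_0$ and $\mu$ has a positive limit.} Fix $u'>0$ smaller than the limit of $u$. Define $\zeta,\theta>0$ and a probability law $\omega$ on $\N$ by
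\[
\zeta e^{\pm\theta}=t_\pm=\frac{\mu(1\pm u')}{1+\mu(1\pm u')},\qquad\omega(c)=\sqrt{(1-t_+)(1-t_-)}\;\zeta^cP_c(\cosh\theta).
\]
That $\omega$ has mass one follows from the generating function of the $P_c$. Expanding the relative entropy $\mathrm{KL}(\geo_\mu\|\,\omega)$ gives the identity
\[
m\sum_c\geo_\mu(c)\log P_c(\cosh\theta)-\theta u'n=-\tfrac12\tau_{n,m}(u'n)-m\,\mathrm{KL}(\geo_\mu\|\,\omega).
\]
For $c\geq1$ we have $R_c=m\geo_\mu(c)+O(n^{2/3})$, and $J_0=o(n)$. So (\ref{first}) and (\ref{chernoff}) imply
\[
\log\cT\leq\tfrac12\big(\tau_{n,m}(un)-\tau_{n,m}(u'n)\big)-m\,\mathrm{KL}(\geo_\mu\|\,\omega)+o(n).
\]
Now $\omega(0)=((1+\mu)^2-\mu^2u'^2)^{-1/2}$, whereas $\geo_\mu(0)=(1+\mu)^{-1}$. By Pinsker's inequality, the relative entropy stays bounded away from $0$ as $u'$ approaches the limit of $u$. The first term, divided by $n$, becomes arbitrarily small. This settles the last case, and completes the proof of Lemma \ref{large} and of Theorem \ref{main}.
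\end{proof}

\end{document}
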